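\documentclass[]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{{\bar u}}
\newcommand{\brho}{{\bar\rho}}
\newcommand{\balpha}{{\bar\alpha}}
\newcommand{\bSigma}{{\bar\Sigma}}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\N}{\mathcal N}
\newcommand{\zin}{z^{\mathrm{in}}}
\newcommand{\zine}{z^{\mathrm{in},\eps}}
\DeclareMathOperator{\dv}{div}

\title[Bubbly flows with two velocities]{Bubbly flows with two velocities.\\ Derivation of a three-dimensional macroscopic model.}
\author{Claude}
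\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive a three-dimensional averaged model in which compressible bubbles and the surrounding liquid have different velocities. The starting point is the motion of a large number of spherical bubbles, with surface tension, in an ideal irrotational liquid. The volume fraction of the gas and the relative velocity are both of order one. For analytic data arranged along a deformed lattice, we prove that the microscopic solutions exist during a time that does not depend on the number of bubbles, and that they converge at an explicit rate to a solution of a two-fluid system with added mass. All the closure laws of this system derive from one cell energy. In the last section, we prove that the convergence fails for data that are only close in $C^\infty$ or in a Gevrey class.
\end{abstract}

\maketitle

\noindent
\textbf{2020 MSC.} 76T10, 76M50, 35Q35, 35A10

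\tableofcontents

\section{Introduction}

A two-fluid model gives to the gas and to the liquid, at every point, a volume fraction and a velocity. Balance principles fix the general form of the equations \cite{DP}, but not the terms through which the phases exchange momentum. To justify these terms, one has to obtain the model as the limit of a description in which every interface is resolved. For viscous compressible fluids with perfect transmission of the stress, this was done in \cite{BHu,BHi,BBL}, and recently for three-dimensional weak solutions in \cite{BZ}. Hillairet, Mathis and Seguin \cite{HMS1,HMS2} included surface tension in a one-dimensional model of bubbles. Three-dimensional models of spherical bubbles have since been analysed for a fixed number of bubbles \cite{LH,BGV}.

The averaged systems justified in these works all have a single velocity. Indeed, viscosity makes the microscopic velocity compact, and in one dimension a bubble cannot overtake the liquid. Two-velocity equations for bubbles in an ideal liquid have been obtained formally, by averaging \cite{BvW,ZP}, from variational principles \cite{Geurst,Wallis,SM} and from kinetic theory \cite{RS,TG,WS}. To our knowledge, no such system has been proved to be the limit of the bubble dynamics. The purpose of this paper is to give such a proof, in three dimensions and without any diluteness assumption.

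\medskip

We first describe the averaged model. It is posed on a torus $\Omega=\R^3/L\Z^3$, with $\det L>0$, and the liquid has density $1$. The unknowns are the volume fractions $\balpha_f,\balpha_g$, the gas density $\brho_g$, the velocities $\bu_f,\bu_g$, and a matrix $F$ whose columns generate the local lattice of bubble centers. They satisfy
\begin{equation}\label{eq_macro}
\left\{
\begin{aligned}
&\p_t\balpha_f+\dv(\balpha_f\bu_f)=0,\\
&\p_t(\balpha_g\brho_g)+\dv(\balpha_g\brho_g\bu_g)=0,\\
&\p_t(\balpha_f\bu_f+J)+\dv\big((\balpha_f\bu_f+J)\otimes\bu_f\big)+\balpha_f\nabla\bar p=-(\nabla\bu_f)^TJ,\\
&\p_t(\balpha_g\brho_g\bu_g-J)+\dv\big((\balpha_g\brho_g\bu_g-J)\otimes\bu_g+\bSigma\big)+\balpha_g\nabla\bar p=(\nabla\bu_f)^TJ,\\
&\p_tF+\bu_g\cdot\nabla F=(\nabla\bu_g)F.
\end{aligned}
\right.
\end{equation}
Here $(\nabla u)_{ij}=\p_ju_i$, and the divergence of a matrix is taken row by row. The number density $n$, the scaled volume $v$ and radius $r$ of the bubbles, and the relative velocity $w$ are given by
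\begin{equation}\label{eq_comp}
\balpha_f+\balpha_g=1,\qquad n=\frac1{\det F},\qquad v=\frac43\pi r^3=\frac{\balpha_g}{n},\qquad w=\bu_f-\bu_g .
\end{equation}
The closure laws read
\begin{equation}\label{eq_closure}
J=n\,\p_w\K,\qquad \bSigma=n\,(\p_F\K)F^T,\qquad \bar p=\mathrm p_g(\brho_g)-\frac{2\bar\gamma_s}{r}+\p_v\K ,
\end{equation}
where the pressure law $\mathrm p_g$ is real-analytic on $(0,\infty)$, the constant $\bar\gamma_s\geq0$ is the scaled surface tension, and
\begin{equation}\label{eq_K}
\K(F,v,w)=\min_V\frac12\int_{\Y}|V-w|^2,\qquad \Y=(\R^3/F\Z^3)\setminus\overline{B(0,r)} .
\end{equation}
The minimum is taken over the divergence-free fields on $\Y$ which are tangent to the sphere and have mean value $w$. So $\K$ is the kinetic energy, per bubble, of the velocity fluctuations in the liquid.

At small volume fraction, the classical leading term of $\K$ is $v|w|^2/4$. If only this term is kept, then $J=\frac12\balpha_gw$, $\bSigma=0$ and $\p_v\K=\frac14|w|^2$. One recognizes the added-mass coefficient $1/2$ and the interfacial pressure of Stuhmiller \cite{Stu}. The structure of \eqref{eq_macro} is the one proposed by Geurst \cite{Geurst} and Wallis \cite{Wallis}, with an added mass that depends on the deformation $F$. The link between added mass and cell problems is discussed in \cite{Wallis,SM}.

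\medskip

We turn to the microscopic model. Let $N$ be an integer and $\eps=1/N$. The torus contains $N^3$ bubbles $B_k^\eps=B(c_k,R_k)$, which we label by $k\in\Z^3$ with $c_{k+Nl}=c_k+Ll$ for $l\in\Z^3$. The bubble $k$ has a constant mass $\eps^3m_k>0$ and a uniform density $\rho_k=\eps^3m_k/|B^\eps_k|$. The surface tension is $\eps\bar\gamma_s$. The liquid fills the complement $\F^\eps$ of the bubbles and obeys the incompressible Euler equations, with velocity $u_f=\nabla\phi$:
\begin{equation}\label{eq_fluid}
\Delta\phi=0,\qquad p_f=-\p_t\phi-\tfrac12|\nabla\phi|^2,\qquad \phi(t,x+Ll)=\phi(t,x)+\Gamma\cdot l .
\end{equation}
The constant vector $\Gamma$ contains the circulations. Denoting by $\nu$ the normal pointing out of the bubbles, we impose
\begin{align}
\label{eq_kin}
&\p_\nu\phi=\dot c_k\cdot\nu+\dot R_k\qquad\text{on }\p B^\eps_k,\\
\label{eq_newton}
&\eps^3m_k\ddot c_k=-\int_{\p B^\eps_k}p_f\,\nu,\qquad
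\frac35\eps^3m_k\ddot R_k=\int_{\p B^\eps_k}\Big(\mathrm p_g(\rho_k)-\frac{2\eps\bar\gamma_s}{R_k}-p_f\Big).
\end{align}
These are the laws of the three-dimensional spherical bubbles of \cite{HMS1,LH}, without viscosity. For the variational derivation of such laws in an ideal liquid, see \cite{BGV}. We shall describe the motion by means of the impulses and the mean potentials
\begin{equation}\label{eq_impulse}
P_k=m_k\dot c_k-\frac1{\eps^3}\int_{\p B^\eps_k}\phi\,\nu,\qquad
\Phi_k=\frac1{|\p B^\eps_k|}\Big(\int_{\p B^\eps_k}\phi-\frac35\eps^3m_k\dot R_k\Big).
\end{equation}

\medskip

Initial data for both systems are built from a \emph{profile}. By this we mean a smooth real function $z=(X,\Phi,P,r,m)$ of a label $\xi\in\R^3$ such that $X-L\xi$, $\Phi-\Gamma\cdot\xi$, $P$, $r$ and $m$ are $\Z^3$-periodic. A profile is \emph{admissible} if $X$ is an orientation-preserving diffeomorphism of $\R^3$ and
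\begin{equation}\label{eq_adm}
m(\xi)>0,\qquad 0<2r(\xi)<|\nabla X(\xi)\,l|\qquad\text{for all }\xi\in\R^3,\ l\in\Z^3\setminus\{0\}.
\end{equation}
Thus we only ask that the bubbles do not touch, and any volume fraction below that of close packing is allowed. The microscopic data \emph{sampled} from $z$ are
\begin{equation}\label{eq_sample}
(c_k,\Phi_k,P_k,R_k/\eps,m_k)=z(\eps k).
\end{equation}
The macroscopic unknowns attached to $z$ are defined at the point $x=X(\xi)$ by $F=\nabla X$, $\brho_g=m/v$, the relations \eqref{eq_comp}, and
\begin{equation}\label{eq_legendre}
\bu_f+\frac J{\balpha_f}=g:=F^{-T}\nabla_\xi\Phi,\qquad m\bu_g-\frac Jn=P+vg .
\end{equation}
This linear system determines $(\bu_f,\bu_g)$: it prescribes the gradient of the positive definite quadratic form $\frac{\balpha_f}{2n}|\bu_f|^2+\frac m2|\bu_g|^2+\K$. The gas velocity can be chosen freely. The only constraint on the liquid velocity is that $\bu_f+J/\balpha_f$ be curl-free, which is the macroscopic trace of irrotationality.

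\medskip

Our main result is that, \emph{for every admissible analytic profile, the microscopic solutions exist on a time interval independent of $N$} ({\bf Theorem \ref{thm_existence}}) \emph{and converge to a solution of \eqref{eq_macro}--\eqref{eq_K}} ({\bf Theorem \ref{thm_cvgce}}). The error on the position and on the velocity of each bubble is $O(\eps^2)$. We also show that the assumption of analyticity is not an artefact of the proof ({\bf Theorem \ref{thm_instability}}). For every lattice and every volume fraction, a uniform state made of statically stable bubbles with a small nonzero relative velocity is unstable, with a growth rate of order $1/\eps$.

Two difficulties have to be overcome:
\begin{itemize}
\item the velocity induced by a bubble decays slowly, and at finite volume fraction the interactions cannot be expanded in pairs;
\item there is no dissipation, and the instability just mentioned excludes uniform stability estimates in Sobolev spaces.
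\end{itemize}
The first one is resolved by the choice of unknowns. The variables \eqref{eq_impulse} are classical in the Hamiltonian theory of bubbles \cite{RS,TG,WS}. We observe that prescribing the $\Phi_k$, rather than the $\dot R_k$, screens the interactions. The full nonlinear vector field is then a sum of holomorphic functions of finitely many neighbors, with exponentially small terms. This puts the system in the form of a lattice model, for which the limit is given by a Cauchy--Born rule (compare \cite{OT}, which treats stable crystals). For the second difficulty, we interpolate the bubbles by an analytic profile and apply a Cauchy--Kowalevski theorem uniformly in $\eps$. Analytic norms were used in this way for point vortices by Caflisch and Lowengrub \cite{CL}.

The scope of the result should be kept in mind. The liquid is inviscid and incompressible, so there is neither drag nor viscous relaxation, and the one-dimensional theorem of \cite{HMS2} is not a special case. The bubbles are constrained to be spherical, the time is short, and disordered arrangements are not covered.

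\medskip

The paper is organized as follows. {\bf Section \ref{sec_cauchy}} contains the uniform Cauchy theory. In {\bf Section \ref{sec_unknowns}}, we relate the microscopic flow to the cell problem, and in {\bf Section \ref{sec_derivation}} we derive \eqref{eq_macro}. {\bf Section \ref{sec_instability}} deals with the instability. The screening estimate is proved in {\bf Appendix \ref{app_screening}}.

\section{Local Cauchy theory for the microscopic system}\label{sec_cauchy}

We split a profile as $z=(Q,Y)$, with $Q=(X,\Phi)$ and $Y=(P,r,m)$. For $s>0$, let $E_s$ be the space of $\Z^3$-periodic holomorphic functions $(Q,Y)$ on the strip $\{\xi\in\mathbb C^3:|\mathrm{Im}\,\xi|<s\}$ such that
\[
\|(Q,Y)\|_s=\sup|Q|+\sup|\nabla Q|+\sup|Y|<\infty .
\]
The matrix $L$ and the vector $\Gamma$ are fixed, so that the difference of two profiles is periodic. This section is devoted to the following statement.

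\begin{Thm}\label{thm_existence}
Let $\zin$ be an admissible real-analytic profile. For every sufficiently small $s_0>0$, there exist positive constants $T,\eps_0,s_*,C$ and admissible profiles $z(t)$, $t\in[0,T]$, with $z(0)=\zin$, such that the following holds. Let $\eps=1/N\leq\eps_0$ and let $\zine$ be a profile with
\[
d_\eps:=\|\zine-\zin\|_{s_0}\leq\eps_0 .
\]
Then the solution of \eqref{eq_fluid}--\eqref{eq_newton} with data sampled from $\zine$ exists on $[0,T]$. The radii of the bubbles and the distances between them stay larger than $\eps/C$. At each time $t\in[0,T]$, this solution is sampled from a profile $z^\eps(t)$ which satisfies
\begin{equation}\label{eq_error}
\|z^\eps(t)-z(t)\|_{s_*}+\|\p_tz^\eps(t)-\p_tz(t)\|_{s_*}\leq C(\eps^2+d_\eps).
\end{equation}
\end{Thm}

One may of course take $\zine=\zin$.

\subsection{Hamiltonian formulation}
The parameter $\eps$ disappears from \eqref{eq_fluid}--\eqref{eq_impulse} in the variables
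\[
y=x/\eps,\qquad\tau=t/\eps,\qquad\psi=\phi/\eps,\qquad C_k=c_k/\eps,\qquad r_k=R_k/\eps,\qquad\varphi_k=\Phi_k/\eps .
\]
We write $B_k=B(C_k,r_k)$, $S_k=\p B_k$ and $v_k=|B_k|$, we denote by $\F$ the complement of the closed balls, and we set
\[
\mathrm q_k=\mathrm p_g(m_k/v_k)-2\bar\gamma_s/r_k,\qquad
\T(\psi)=\nabla\psi\otimes\nabla\psi-\tfrac12|\nabla\psi|^2I .
\]
The tensor $\T(\psi)$ is divergence-free when $\psi$ is harmonic.

A \emph{configuration} is a sequence $Z=(Q_k,Y_k)_{k\in\Z^3}$, with $Q_k=(C_k,\varphi_k)$ and $Y_k=(P_k,r_k,m_k)$. We call it \emph{periodic} if, for all $l$ in a subgroup of finite index of $\Z^3$, we have $Y_{k+l}=Y_k$ and $Q_{k+l}-Q_k$ does not depend on $k$. Assume that $Z$ is real and periodic, with positive masses and disjoint closed balls. Consider
\begin{equation}\label{eq_I}
\begin{gathered}
\mathcal I(Z,\psi)=\frac12\int_\F|\nabla\psi|^2+\sum_k\Big(\frac{m_k}2|U_k|^2+\frac{3m_k}{10}b_k^2\Big),\\
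U_k=\frac1{m_k}\Big(P_k+\int_{S_k}\psi\nu\Big),\qquad b_k=\frac5{3m_k}\int_{S_k}(\psi-\varphi_k),
\end{gathered}
\end{equation}
where the integral and the sum are taken over one period. The \emph{potential} $\psi[Z]$ is the minimizer of $\mathcal I(Z,\cdot)$ among the functions such that $\psi(y+C_l-C_0)=\psi(y)+\varphi_l-\varphi_0$ for every period $l$. It exists and is unique by the Lax--Milgram theorem, and it satisfies
\begin{equation}\label{eq_EL}
\int_\F\nabla\psi\cdot\nabla\zeta+\sum_k\int_{S_k}(U_k\cdot\nu+b_k)\,\zeta=0
\end{equation}
for all $\zeta\in H^1(\F)$ with bounded support. In other words, $\psi$ is harmonic and $\p_\nu\psi=U_k\cdot\nu+b_k$ on $S_k$. By transport to a fixed domain and elliptic regularity, $\psi[Z]$ is smooth up to the boundary and depends smoothly on the finitely many parameters of $Z$.

\begin{Prop}\label{prop_ode}
For periodic motions, \eqref{eq_fluid}--\eqref{eq_impulse} is equivalent to $\psi=\psi[Z]$ together with
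\begin{equation}\label{eq_ode}
\left\{
\begin{aligned}
&C_k'=U_k,\qquad
\varphi_k'=-\mathrm q_k+\frac1{|S_k|}\int_{S_k}\Big((U_k+b_k\nu)\cdot\nabla\psi-\frac12|\nabla\psi|^2\Big)+\frac{6m_kb_k^2}{5r_k|S_k|},\\
&P_k'=-\int_{S_k}\T(\psi)\nu,\qquad r_k'=b_k,\qquad m_k'=0,
\end{aligned}
\right.
\end{equation}
where the prime denotes $d/d\tau$. Let $W_k(v_k)$ be a primitive of $-\mathrm q_k$ with respect to $v_k$, and let $H=\mathcal I(Z,\psi[Z])+\sum_kW_k(v_k)$. Then \eqref{eq_ode} is the Hamiltonian system
\[
Q_k'=\frac{\p H}{\p(P_k,v_k)},\qquad (P_k,v_k)'=-\frac{\p H}{\p Q_k}.
\]
\end{Prop}

\begin{proof}
The definitions \eqref{eq_impulse} say that $C_k'=U_k$ and $r_k'=b_k$. Given this, the harmonicity of $\psi$ and \eqref{eq_kin} amount to \eqref{eq_EL}, that is, to $\psi=\psi[Z]$. For such a motion we have
\[
\frac d{d\tau}\int_{S_k}\psi\nu=\int_{S_k}(\p_\tau\psi\,\nu+\p_\nu\psi\,\nabla\psi),\qquad
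\frac d{d\tau}\frac1{|S_k|}\int_{S_k}\psi=\frac1{|S_k|}\int_{S_k}\big(\p_\tau\psi+(U_k+b_k\nu)\cdot\nabla\psi\big).
\]
The first identity is the Reynolds formula applied to the gradient of a smooth extension of $\psi$ to $B_k$. We differentiate \eqref{eq_impulse} and use $\p_\tau\psi=-p_f-\frac12|\nabla\psi|^2$. We find that $P_k'$ and $\varphi_k'$ exceed the right-hand sides in \eqref{eq_ode} by
\[
m_kC_k''+\int_{S_k}p_f\nu\qquad\text{and}\qquad-\frac1{|S_k|}\Big(\frac35m_kr_k''-\int_{S_k}(\mathrm q_k-p_f)\Big)
\]
respectively. These quantities vanish if and only if \eqref{eq_newton} holds.

Since $\psi$ is a minimizer, it can be frozen when we differentiate $H$. This gives $\p H/\p P_k=U_k$ and $\p H/\p\varphi_k=-|S_k|b_k$. To move the bubbles, we transport $\psi$ along a vector field $\vartheta$. The Dirichlet energy then varies at the rate
\begin{equation}\label{eq_hadamard}
-\int_\F\T(\psi):\nabla\vartheta ,
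\end{equation}
which equals $\sum_k\int_{S_k}\vartheta\cdot\T(\psi)\nu$ if $\vartheta$ is periodic. Let $\vartheta$ vanish near all the bubbles of a period except $B_k$. If $\vartheta$ is constant near $B_k$, we obtain $\p H/\p C_k=-P_k'$. If $\vartheta=(y-C_k)/r_k$ near $B_k$, then $\int_{S_k}\psi\nu$ and $b_k$ vary like $r_k^2$, and
\[
\frac{\p H}{\p r_k}=\int_{S_k}\Big(|\p_\nu\psi|^2-\frac12|\nabla\psi|^2\Big)+\frac2{r_k}U_k\cdot\int_{S_k}\psi\nu+\frac{6m_kb_k^2}{5r_k}-|S_k|\mathrm q_k .
\]
This is $|S_k|\varphi_k'$, because the tangential gradient of $\psi$ has integral $\frac2{r_k}\int_{S_k}\psi\nu$ over $S_k$.
\end{proof}

In particular, the microscopic Cauchy problem has a unique maximal solution for each $N$. We denote by $(\mathcal U(Z),\mathcal V(Z))$ the values of $(Q_0',Y_0')$ given by \eqref{eq_ode}. The other bubbles are recovered by a shift of the labels. These functions do not change when a constant is added to all the $Q_k$. Moreover, the reflection
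\[
(\mathcal RZ)_k=(-Q_{-k},Y_{-k})
\]
changes $\psi(y)$ into $-\psi(-y)$ and $(U_0,b_0)$ into $(U_0,-b_0)$. Hence
\begin{equation}\label{eq_parity}
\mathcal U(\mathcal RZ)=\mathcal U(Z),\qquad\mathcal V(\mathcal RZ)=-\mathcal V(Z),\qquad H(\mathcal RZ)=H(Z).
\end{equation}

\subsection{Screening estimates}\label{sec_screening}
Let $I_M=\{-M,\dots,M\}^3$ and $I_\infty=\Z^3$. For real or complex configurations, we use the seminorms
\[
|Z|_M=\sup_{k\in I_M}|Y_k|+\sup\{|Q_k-Q_j|:\ k,j\in I_M,\ |k-j|=1\}.
\]
For $\delta\in(0,1)$, let $\mathcal A_\delta$ be the set of real configurations, periodic or not, such that
\begin{itemize}
\item $|Z|_\infty\leq1/\delta$, and $r_k,m_k\geq\delta$ for all $k$,
\item $|C_k-C_j|\geq\max(r_k+r_j+\delta,\ \delta|k-j|)$ for $k\neq j$,
\item every point of $\R^3$ lies within distance $1/\delta$ of some $C_k$.
\end{itemize}
In this subsection, constants depend only on $\delta$, $\mathrm p_g$ and $\bar\gamma_s$.

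To each $Z\in\mathcal A_\delta$ we attach a partition of unity. Fix smooth functions $\omega_1,\omega_2$ with values in $[0,1]$, such that $\omega_1=1$ on $B(0,2/\delta)$, $\omega_1=0$ outside $B(0,3/\delta)$, $\omega_2=0$ on $(-\infty,\delta/8]$ and $\omega_2=1$ on $[\delta/4,\infty)$. We set
\[
\tilde\theta_k(y)=\omega_1(y-C_k)\prod_{j\neq k}\omega_2(|y-C_j|-r_j),\qquad\theta_k[Z]=\tilde\theta_k\Big/\sum_j\tilde\theta_j .
\]
The denominator is at least $1$. The function $\theta_k$ equals $1$ within distance $\delta/8$ of $B_k$. It depends smoothly on $y$ and on a bounded number of neighboring bubbles, with uniformly bounded derivatives.

Fix $Z^*\in\mathcal A_\delta$ with $Q_0^*=0$, and mark with a star the objects attached to it. Let $Z$ be a configuration with $Q_0=0$ and $|Z-Z^*|_M<\eta$, where $\eta$ is small. We extend $\tilde Z=Z-Z^*$ from $I_M$ to $\Z^3$ by composition with the projection onto $I_M$, and we define
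\begin{equation}\label{eq_Lambda}
\Lambda(y)=y+\sum_k\theta_k^*(y)\Big(\tilde C_k+\frac{\tilde r_k}{r_k^*}(y-C_k^*)\Big).
\end{equation}
Since $\sum_k\nabla\theta_k^*=0$, we have $|\nabla\Lambda-I|\leq C\eta$. For real $Z$, the map $\Lambda$ is therefore a diffeomorphism. Near $B_k^*$, for $k\in I_M$, it is a similarity onto $B_k$. Taking $\eta$ smaller if necessary, a real configuration with $|Z-Z^*|_\infty<\eta$ belongs to $\mathcal A_{\delta/2}$.

Let $\psi^M[Z]$ be the minimizer of \eqref{eq_I} in the whole space when only the bubbles $k\in I_M$ are present, among the functions whose gradient is square integrable. We put
\[
D=\F^*\cap B(0,4/\delta),\qquad\hat\psi^M[Z]=(\psi^M[Z]\circ\Lambda)|_D .
\]
For $M$ large, the restriction of $\Lambda$ to $D$ does not depend on $M$.

\begin{Prop}\label{prop_screening}
There exist $\eta,\kappa,C>0$ and an integer $M_0$ with the following properties.
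\begin{itemize}
\item[i)] For $M\geq M_0$, the map $Z\mapsto\hat\psi^M[Z]\in H^1(D)$ extends holomorphically to the complex ball $|Z-Z^*|_M<\eta$. On this ball, $\|\hat\psi^M\|_{H^1(D)}\leq C$ and, if $M>M_0$,
\[
\|\hat\psi^M-\hat\psi^{M-1}\|_{H^1(D)}\leq Ce^{-\kappa M}.
\]
\item[ii)] If $Z^*$ is periodic, then $\|\psi[Z^*]-\psi^M[Z^*]\|_{H^1(D)}\leq Ce^{-\kappa M}$, whatever the period.
\end{itemize}
\end{Prop}

The proof is given in Appendix \ref{app_screening}. Let $\mathcal O_M$ be the set of complex configurations such that $|Z-Z^*|_M<\eta$ for some $Z^*\in\mathcal A_\delta$.

\begin{Cor}\label{cor_field}
There exist holomorphic functions $f_M$ on $\mathcal O_M$, for $M\geq M_0$, with $|f_M|\leq Ce^{-\kappa M}$, such that
\begin{equation}\label{eq_series}
(\mathcal U,\mathcal V)(Z)=\sum_{M\geq M_0}f_M(Z)
\end{equation}
for every real periodic $Z\in\mathcal O_\infty$. The function $f_M$ depends only on the $Q_k-Q_0$ and $Y_k$ with $k\in I_M$, and it has the parities of $(\mathcal U,\mathcal V)$ in \eqref{eq_parity}.
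\end{Cor}

\begin{proof}
For real $Z$, let $\mathcal W_M(Z)$ be the right-hand side of \eqref{eq_ode} for $k=0$, computed with $\psi^M$. In the shell of width $\delta/8$ around $B_0^*$, the function $\hat\psi^M$ is harmonic, and its normal derivative on $S_0^*$ is an affine function of $\nu$. These properties define a closed subspace of $H^1$ of the shell, so they persist for complex $Z$. On this subspace, elliptic regularity bounds $|\hat\psi^M|+|\nabla\hat\psi^M|$ on $S_0^*$ by the $H^1$ norm.

Now $\mathcal W_M$ is a polynomial of degree two in these boundary values, with coefficients that are holomorphic in $Y_0$ if $\eta$ is small. Hence it extends holomorphically to the ball around $Z^*$, where $|\mathcal W_M|\leq C$ and $|\mathcal W_M-\mathcal W_{M-1}|\leq Ce^{-\kappa M}$. The extensions obtained from two base points coincide. Indeed, the intersection of the two balls is convex and invariant under conjugation, and the extensions agree at its real points.

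We take $f_{M_0}=\mathcal W_{M_0}$ and $f_M=\mathcal W_M-\mathcal W_{M-1}$. The parities hold for real $Z$ because $I_M$ is symmetric, and they extend by analyticity. Finally, \eqref{eq_series} follows from item ii) of Proposition \ref{prop_screening}, applied to $Z\in\mathcal A_{\delta/2}$.
\end{proof}

From now on, \eqref{eq_series} defines $\mathcal U$ and $\mathcal V$ on the whole of $\mathcal O_\infty$.

\subsection{Proof of Theorem \ref{thm_existence}}
Given $z=(Q,Y)$ and a real number $\eps$, of either sign or zero, we define the configuration seen from the label $\xi$:
\[
Z^\eps[z](\xi)=\Big(\int_0^1\nabla Q(\xi+\sigma\eps k)\,k\,d\sigma,\ Y(\xi+\eps k)\Big)_{k\in\Z^3}.
\]
For $\eps\neq0$, the first entry is $(Q(\xi+\eps k)-Q(\xi))/\eps$. For $\eps=0$, we obtain an exact lattice. Note that $Z^{-\eps}=\mathcal RZ^\eps$.

There exist $\delta,\eps_0>0$ such that $Z^\eps[\zin](\xi)\in\mathcal A_\delta$ for all $\xi\in\R^3$ and $|\eps|\leq\eps_0$. Indeed, $X^{\rm in}$ is bi-Lipschitz and onto, which gives all the conditions except the separation of bubbles with $|k-j|$ bounded. This last condition follows from \eqref{eq_adm} by continuity and compactness.

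Let $\eta$ be associated with $\delta$. We take $s_0\leq1$ so small that $\zin$ extends holomorphically beyond the strip of width $s_0$, and that the sum of the variations of $\nabla Q^{\rm in}$ and $Y^{\rm in}$ between $\mathrm{Re}\,\xi$ and $\xi$ is at most $\eta/4$ in this strip. If $s\leq s_0$, $\|z-\zin\|_s<\eta/4$ and $|\mathrm{Im}\,\xi|<s$, we then have
\begin{equation}\label{eq_inside}
\big|Z^\eps[z](\xi)-Z^\eps[\zin](\mathrm{Re}\,\xi)\big|_\infty<\eta/2 .
\end{equation}
So we may define, writing $Z^\eps$ for $Z^\eps[z](\xi)$,
\[
\N_\eps[z](\xi)=\big(\mathcal U(Z^\eps),\ \eps^{-1}\mathcal V(Z^\eps)\big),\qquad
\N_0[z](\xi)=\big(\mathcal U(Z^0),\ \p_\eps\mathcal V(Z^\eps)|_{\eps=0}\big).
\]

\begin{Lem}\label{lem_N}
Let $0<s'<s\leq s_0$ and $0\leq\eps\leq\eps_0$. If $\|z-\zin\|_s<\eta/8$ and $\|z'-\zin\|_s<\eta/8$, then
\begin{gather}
\label{eq_N1}
\|\N_\eps[z]\|_{s'}\leq\frac C{s-s'},\qquad\|\N_\eps[z]-\N_\eps[z']\|_{s'}\leq\frac C{s-s'}\|z-z'\|_s,\\
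\label{eq_N2}
\|\N_\eps[z]-\N_0[z]\|_{s'}\leq\frac{C\eps^2}{(s-s')^3}.
\end{gather}
\end{Lem}

\begin{proof}
Assume first only that $\|z-\zin\|_s<\eta/4$. The functions $\mathcal U(Z^\eps)$ and $\mathcal V(Z^\eps)$ are periodic, holomorphic and bounded in the strip of width $s$, and they are holomorphic in $z$. For $|\mathrm{Im}\,\xi|<s'$ and $1\leq j\leq3$, the Cauchy estimates in $\xi$ give
\[
|\p_\eps^jZ^\eps|_M\leq CM^{j+1}(s-s')^{-j}.
\]
By \eqref{eq_inside} and the Cauchy estimates in $Z$, the first three derivatives of $f_M$ at $Z^\eps$ are bounded by $Ce^{-\kappa M}$ with respect to $|\cdot|_M$. The chain rule yields, for $|\eps|\leq\eps_0$,
\[
|\p_\eps^j(\mathcal U,\mathcal V)(Z^\eps)|\leq C(s-s')^{-j}\sum_MM^{2j}e^{-\kappa M}\leq C(s-s')^{-j}.
\]
By \eqref{eq_parity}, $\mathcal U(Z^\eps)$ is even in $\eps$ and $\mathcal V(Z^\eps)$ is odd. Taylor's formula at $\eps=0$ then gives
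\[
|\eps^{-1}\mathcal V(Z^\eps)|\leq\frac C{s-s'},\qquad
|\mathcal U(Z^\eps)-\mathcal U(Z^0)|\leq\frac{C\eps^2}{(s-s')^2},\qquad
\big|\eps^{-1}\mathcal V(Z^\eps)-\p_\eps\mathcal V(Z^\eps)|_{\eps=0}\big|\leq\frac{C\eps^2}{(s-s')^3}.
\]
The gradient of the component $\mathcal U$ costs one more Cauchy estimate, in an intermediate strip. This proves \eqref{eq_N2} and the first bound in \eqref{eq_N1} on the ball of radius $\eta/4$. Since $\N_\eps$ is holomorphic in $z$, the second bound follows on the ball of radius $\eta/8$.
\end{proof}

We use the theorem of Nirenberg and Nishida \cite{Nishida} in the following form. \emph{Let $(E_s)_{0<s\leq s_0}$ be a scale of Banach spaces, with $E_s\subset E_{s'}$ and $\|\cdot\|_{s'}\leq\|\cdot\|_s$ for $s'<s$. Assume that $\N$ maps the ball of radius $\varrho$ of $E_s$ into $E_{s'}$, with Lipschitz constant $C/(s-s')$, and that $\|\N[0]\|_{s'}\leq C/(s_0-s')$. Then there are a constant $a_0>0$, depending only on $C,\varrho,s_0$, and a unique solution of $\dot y=\N[y]$, $y(0)=0$, which for every $s<s_0$ is of class $C^1$ with values in that ball for $|t|<a_0(s_0-s)$.}

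We reduce $\eps_0$ so that $\eps_0\leq\eta/16$, and we apply this theorem with $\varrho=\eta/16$ to the functions of $E_s$ which are real for real $\xi$. We obtain solutions of
\begin{equation}\label{eq_profile}
\p_tz^\eps=\N_\eps[z^\eps],\quad z^\eps(0)=\zine,\qquad\qquad\p_tz=\N_0[z],\quad z(0)=\zin .
\end{equation}
They stay at distance less than $\eta/8$ from $\zin$ in $E_{s_0/2}$ for $t\leq T_1=a_0s_0/4$.

For $\eps=1/N$, the configuration $Z^\eps[z^\eps](\eps k)$ is real and periodic. Up to a constant in $Q$, it is the shift by $k$ of $Z^\eps[z^\eps](0)$. So the first equation in \eqref{eq_profile}, evaluated at $\xi=\eps k$, is exactly \eqref{eq_ode}. By Proposition \ref{prop_ode}, the samples of $z^\eps(t)$ form the microscopic solution. Their configuration stays in $\mathcal A_{\delta/2}$, which gives the lower bounds on the radii and on the distances. For $\eps=0$, the same inclusion gives \eqref{eq_adm} for $z(t)$, and $X(t)$ is a diffeomorphism because $\nabla X(t)$ is uniformly close to $\nabla X^{\rm in}$.

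It remains to prove \eqref{eq_error}. Let $s_1=s_0/4$, $\tilde z=z^\eps-z$ and $d=d_\eps+C\eps^2$. For $s<s_1$, Lemma \ref{lem_N} gives
\[
\|\tilde z(t)\|_s\leq d+C\int_0^t\frac{\|\tilde z(t')\|_{s(t')}}{s(t')-s}\,dt'
\]
for any continuous choice of $s(t')\in(s,s_1]$. Set $b=1/(8C)$ and $\mu(t,s)=s_1-s-t/b$. Let $K$ be the supremum of $\mu(t,s)\|\tilde z(t)\|_s$ over $t\leq T_1$ and $\mu(t,s)>0$, which is finite. The choice $s(t')=s+\mu(t',s)/2$ leads to
\[
\|\tilde z(t)\|_s\leq d+4CK\int_0^t\frac{dt'}{\mu(t',s)^2}\leq d+\frac K{2\mu(t,s)} .
\]
Hence $K\leq2s_1d$, so that $\|\tilde z(t)\|_{s_1/2}\leq8d$ for $t\leq T=\min(T_1,bs_1/4)$. With $s_*=s_1/4$, the bound on $\p_t\tilde z$ follows from \eqref{eq_profile} and Lemma \ref{lem_N}. The proof of Theorem \ref{thm_existence} is complete. \qed

\section{Construction of macroscopic unknowns}\label{sec_unknowns}

We now express $\N_0$ in terms of the unknowns of \eqref{eq_macro}. In this section, $z$ is a profile with $\|z-\zin\|_s<\eta/8$ for some fixed $s\leq s_0$. The configurations $Z^\eps[z](\xi)$, $\xi\in\R^3$, belong to $\mathcal A_{\delta/2}$. We use the functions $\theta_k$ and Proposition \ref{prop_screening} with $\delta'=\delta/2$ in place of $\delta$.

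\subsection{The cell problem}
Fix $(F,r)$ and write $S=\p B(0,r)$. We have $|\Y|=\det F-v=\balpha_f/n$. Given $e\in\R^3$, let $\chi$ be the odd harmonic function outside the lattice of balls such that $\p_\nu\chi=0$ and $\chi-e\cdot y$ is periodic. For a divergence-free field $f$ on $\Y$, we define
\[
\langle f\rangle=\int_\Y f+\int_S(f\cdot\nu)\,y ,
\]
and we apply this row by row to matrices. If $f$ is the restriction of a smooth divergence-free field on the whole torus, then $n\langle f\rangle$ is the mean value of that field. Let $\Xi=\sum_ll\,\theta_l$, where the $\theta_l$ are attached to the lattice. Then $\Xi-F^{-1}y$ is periodic and $\Xi$ vanishes near $S$, so an integration by parts gives
\begin{equation}\label{eq_Xi}
\int_\Y(\nabla\Xi)f=F^{-1}\langle f\rangle .
\end{equation}

\begin{Prop}\label{prop_cell}
The map $e\mapsto w=|\Y|^{-1}\int_\Y\nabla\chi$ is a linear bijection, and $\nabla\chi$ is the minimizer in \eqref{eq_K}. With $\beta=w\cdot e-\frac12|w|^2$, there holds
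\begin{gather}
\label{eq_Kw}
\p_w\K=|\Y|(e-w)=\int_S\chi\nu-ve,\\
\label{eq_Kv}
\p_v\K=\frac1{2|S|}\int_S|\nabla\chi|^2-\beta,\qquad
\bSigma=n\langle\T(\chi)\rangle+\beta I-\balpha_f\,e\otimes w .
\end{gather}
\end{Prop}

\begin{proof}
If $V$ is divergence-free and tangent to $S$, then $\int_\Y V\cdot\nabla\chi=e\cdot\int_\Y V$. It follows that $e\mapsto w$ is symmetric and positive definite, that $\nabla\chi$ is the minimizer, and that $\K=\frac12|\Y|(e-w)\cdot w$. This gives the first identity in \eqref{eq_Kw}. The second one is obtained by integrating $\nabla(\chi-e\cdot y)$ over $\Y$.

Let $\mathcal E(F,v,G)$ be the minimum of $\frac12\int_\Y|\nabla\zeta|^2$ under the constraint $\zeta(y+Fl)=\zeta(y)+G\cdot l$. For $G=F^Te$, it is attained at $\chi$ and equals $\frac12|\Y|e\cdot w$. Therefore
\[
\K(F,v,w)=\max_G\Big\{(\det F-v)\Big(w\cdot F^{-T}G-\frac12|w|^2\Big)-\mathcal E(F,v,G)\Big\},
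\]
and we may differentiate in $(F,v)$ with $G$ frozen. The derivatives of $\mathcal E$ are given by \eqref{eq_hadamard}. With a periodic field $\vartheta$ equal to $y/r$ near $S$, we find $\p_v\mathcal E=-\frac1{2|S|}\int_S|\nabla\chi|^2$, which proves the first formula in \eqref{eq_Kv}. A variation of $F$ in the direction $AF$, where $A$ is a matrix, is produced by $\vartheta=AF\Xi$. By \eqref{eq_Xi}, the derivative of $\mathcal E$ is then $-A:\langle\T(\chi)\rangle$. So the derivative of $\K$ is
\[
(\det F)\,\beta\operatorname{tr}A-|\Y|\,A:(e\otimes w)+A:\langle\T(\chi)\rangle ,
\]
which is the second formula.
\end{proof}

\begin{Cor}\label{cor_lattice}
Let $\bu_f,\bu_g,g$ be attached to $z$ at the label $\xi$ by \eqref{eq_legendre}. Then the potential of $Z^0[z](\xi)$ is $\psi^0=\bu_g\cdot y+\chi$, where $\chi$ corresponds to $e=g-\bu_g$. Moreover,
\begin{gather}
\label{eq_U0}
\mathcal U(Z^0)=\Big(\bu_g,\ \frac12|\bu_g|^2-\beta-\bar p\Big),\qquad n\langle\nabla\psi^0\rangle=\balpha_f\bu_f+\balpha_g\bu_g,\\
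\label{eq_T0}
n\langle\T(\psi^0)\rangle=\bSigma+g\otimes(\bu_g+\balpha_fw)-\Big(\bu_f\cdot g-\frac12|\bu_f|^2\Big)I .
\end{gather}
\end{Cor}

\begin{proof}
Let $e$ correspond to $w=\bu_f-\bu_g$. By \eqref{eq_Kw}, the relations \eqref{eq_legendre} read $g=\bu_g+e$ and $P=m\bu_g-\int_S\psi^0\nu$. So $\psi^0$ has the right periods and solves \eqref{eq_EL}, with $U_k=\bu_g$ and $b_k=0$. Since $\bu_g\cdot\nabla\psi^0-\frac12|\nabla\psi^0|^2=\frac12|\bu_g|^2-\frac12|\nabla\chi|^2$, the value of $\mathcal U(Z^0)$ follows from \eqref{eq_Kv} and \eqref{eq_closure}. The value of $\langle\nabla\psi^0\rangle$ follows from $\p_\nu\psi^0=\bu_g\cdot\nu$. Next, we write
\[
\T(\psi^0)=\T(\chi)+\bu_g\otimes\nabla\chi+\Big[\nabla\psi^0\otimes\bu_g-\Big(\bu_g\cdot\nabla\psi^0-\frac12|\bu_g|^2\Big)I\Big].
\]
The bracket is divergence-free on the whole torus, for any smooth extension of $\psi^0$ to the ball. Its mean value is obtained by replacing $\nabla\psi^0$ with $g$. We also have $n\langle\bu_g\otimes\nabla\chi\rangle=\balpha_f\bu_g\otimes w$. We conclude with \eqref{eq_Kv} and the identity
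\begin{equation}\label{eq_beta}
\bu_g\cdot g-\tfrac12|\bu_g|^2+\beta=\bu_f\cdot g-\tfrac12|\bu_f|^2 .\qedhere
\end{equation}
\end{proof}

\subsection{Fluid unknowns}
The flow around each bubble is close to the flow in the corresponding cell.

\begin{Prop}\label{prop_local}
Let $f$ be a polynomial of degree at most two, and let $\varpi$ denote $\theta_0$ or a component of $\theta_0\nabla\theta_l$. For a periodic configuration $Z$, set
\[
\mathcal M(Z)=\int_\F\varpi[Z]\,f(\nabla\psi[Z]).
\]
Then, for $\eps=1/N$ small enough and all $\xi\in\R^3$, we have $|\mathcal M(Z^\eps[z](\xi))-\mathcal M(Z^0[z](\xi))|\leq C\eps$. The constant is uniform with respect to $z$.
\end{Prop}

\begin{proof}
We take $Z^*=Z^0$ as a base point. We have $|Z^\eps-Z^0|_M\leq C\eps M^2$, so $Z^\eps$ lies in the inner half of the ball of Proposition \ref{prop_screening} for all $M\leq M_\eps=\lfloor\eps^{-1/4}\rfloor$. The Cauchy estimates, applied to $\hat\psi^{M_0}$ and to each $\hat\psi^M-\hat\psi^{M-1}$, give
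\[
\|\hat\psi^{M_\eps}[Z^\eps]-\hat\psi^{M_\eps}[Z^0]\|_{H^1(D)}\leq C\sum_Me^{-\kappa M}\eps M^2\leq C\eps .
\]
Also, $\|\Lambda-\mathrm{id}\|_{C^1(D)}\leq C\eps$. We apply item ii) of Proposition \ref{prop_screening} to $Z^\eps$ and to $Z^0$. This shows that $\psi[Z^\eps]\circ\Lambda-\psi[Z^0]$ is $O(\eps)$ in $H^1(\F^*\cap B(0,7/(2\delta')))$. This set contains the part of $\F^*$ where $\varpi[Z^\eps]\circ\Lambda$ or $\varpi[Z^0]$ is nonzero, and these two weights differ by $O(\eps)$. The change of variables $\Lambda$ concludes the proof.
\end{proof}

\subsection{Bubble unknowns}
It remains to compute the second component of $\N_0$. We denote its entries by $\N_0^P$, $\N_0^r$ and $\N_0^m=0$.

\begin{Prop}\label{prop_flux}
In the variable $x=X(\xi)$, there holds
\[
4\pi r^2n\,\N_0^r[z]=\dv\big(n\langle\nabla\psi^0\rangle\big),\qquad n\,\N_0^P[z]=-\dv\big(n\langle\T(\psi^0)\rangle\big).
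\]
\end{Prop}

\begin{proof}
Let $\eps=1/N$, and let $\psi$ and $\theta_k$ be attached to $Z^\eps[z](0)$. Let $f$ be either $\nabla\psi$ or a row of $\T(\psi)$, and let $f^0$ be the corresponding field built with $\psi^0$. Put $j_k=\int_{S_k}f\cdot\nu$. By \eqref{eq_ode}, $j_k$ is either $|S_k|r_k'$ or a component of $-P_k'$. By \eqref{eq_N2}, we thus have $\eps^{-1}j_k=j(\eps k)+O(\eps^2)$, where $j$ is either $4\pi r^2\N_0^r[z]$ or a component of $-\N_0^P[z]$.

Let $h(\xi)$ be smooth and periodic. The function $\sum_lh(\eps l)\theta_l$ equals $h(\eps k)$ on $S_k$, and $f$ is divergence-free. Summing over $k$ modulo $N$, and using $\sum_l\nabla\theta_l=0$, we obtain
\[
\eps^3\sum_kh(\eps k)\frac{j_k}\eps=-\eps^3\sum_k\sum_l\frac{h(\eps k+\eps l)-h(\eps k)}\eps\int_\F\theta_k\,f\cdot\nabla\theta_{k+l}.
\]
Only a bounded set of indices $l$ contributes. We apply Proposition \ref{prop_local} at $\xi=\eps k$ and let $N\to\infty$. In view of \eqref{eq_Xi}, this gives
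\[
\int_{[0,1]^3}h\,j\,d\xi=-\int_{[0,1]^3}\nabla h\cdot\Big(\int_\Y(\nabla\Xi)f^0\Big)d\xi=-\int_{[0,1]^3}\nabla h\cdot F^{-1}\langle f^0\rangle\,d\xi .
\]
Hence $j=\dv_\xi(F^{-1}\langle f^0\rangle)$. By the Piola identity, this is $n^{-1}\dv_x(n\langle f^0\rangle)$.
\end{proof}

\section{Derivation of a macroscopic model}\label{sec_derivation}

We can now state the convergence result. We denote by $a=4\pi r^2n$ the density of interfacial area.

\begin{Thm}\label{thm_cvgce}
In the setting of Theorem \ref{thm_existence}, the macroscopic unknowns attached to $z(t)$ solve \eqref{eq_macro}--\eqref{eq_K} on $[0,T]\times\Omega$. For all $t\in[0,T]$ and all $k$, the microscopic solution satisfies $|\dot R_k|\leq C\eps$ and
\begin{equation}\label{eq_cv1}
|c_k-X(t,\eps k)|+|\dot c_k-\bu_g(t,c_k)|+\Big|\frac{R_k}\eps-r(t,c_k)\Big|+|\rho_k-\brho_g(t,c_k)|\leq C(\eps^2+d_\eps).
\end{equation}
Moreover, for all $t\in[0,T]$ and every Lipschitz function $h$ on $\Omega$, the quantities
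\begin{equation}\label{eq_cv2}
\begin{gathered}
\int_{\F^\eps}h-\int_\Omega\balpha_fh,\qquad\int_{\F^\eps}u_fh-\int_\Omega\balpha_f\bu_fh,\qquad\eps\int_{\p\F^\eps}h-\int_\Omega ah,\\
\int_{\F^\eps}\frac{|u_f|^2}2h-\int_\Omega\Big(\balpha_f\frac{|\bu_f|^2}2+n\K\Big)h
\end{gathered}
\end{equation}
are bounded by $C(\eps+d_\eps)\|h\|_{W^{1,\infty}}$.
\end{Thm}

In \eqref{eq_cv1}, the macroscopic unknowns are regarded as functions of $(t,x)$. We prove the estimates first, and then the equations.

\subsection{Convergence of the microscopic unknowns}
By \eqref{eq_profile} and \eqref{eq_U0}, we have $\p_tX=\bu_g(t,X)$. So \eqref{eq_cv1} follows from \eqref{eq_error}, and so does the bound on $\dot R_k=\eps\,\p_tr^\eps(t,\eps k)$.

Let $f$ be a polynomial of degree at most two. By Proposition \ref{prop_screening}, $\nabla\psi$ is bounded in $L^2$ on the support of each $\theta_k$. Hence
\[
\int_{\F^\eps}f(u_f)\,h=\eps^3\sum_kh(c_k)\int_\F\theta_kf(\nabla\psi)+O(\eps)\|h\|_{W^{1,\infty}} .
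\]
Proposition \ref{prop_local} allows us to replace the last integral, up to $O(\eps)$, by the cell integral $\int_\Y f(\nabla\psi^0)$ attached to $z^\eps(t)$ at $\xi=\eps k$. This cell integral is a smooth function of $(\nabla Q,Y)(\xi)$. By \eqref{eq_error}, we may therefore replace $z^\eps$ with $z$. We are left with a Riemann sum and, since $d\xi=n\,dx$, we arrive at
\[
\int_{\F^\eps}f(u_f)\,h=\int_\Omega h\,n\int_\Y f(\bu_g+\nabla\chi)\,dy\,dx+O(\eps+d_\eps)\|h\|_{W^{1,\infty}} .
\]
By Proposition \ref{prop_cell}, the choices $f(u)=1$, $u$ and $|u|^2/2$ give three of the quantities in \eqref{eq_cv2}. The integral over $\p\F^\eps$ is handled directly by \eqref{eq_cv1} and a Riemann sum.

\subsection{Mass and momentum equations}
Let $D_t=\p_t+\bu_g\cdot\nabla$, which is the time derivative at fixed $\xi$. Differentiating $\p_tX=\bu_g(t,X)$ with respect to $\xi$, we obtain the last equation in \eqref{eq_macro}, and hence
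\[
\p_tn+\dv(n\bu_g)=0 .
\]
It follows that $nD_th=\p_t(nh)+\dv(nh\bu_g)$ for any function $h$. With $h=m$, which satisfies $D_tm=0$, this is the mass equation of the gas. With $h=v$, Proposition \ref{prop_flux} and \eqref{eq_U0} yield
\[
\p_t\balpha_g+\dv(\balpha_g\bu_g)=\dv(\balpha_f\bu_f+\balpha_g\bu_g),
\]
which is the mass equation of the liquid.

In the variable $x$ we have $g=\nabla\Phi$, and \eqref{eq_U0} gives $D_t\Phi=\frac12|\bu_g|^2-\beta-\bar p$. By \eqref{eq_beta}, this is the Bernoulli law $\p_t\Phi+\bu_f\cdot g-\frac12|\bu_f|^2+\bar p=0$. Taking the gradient, we get
\begin{equation}\label{eq_bernoulli}
\p_tg+\nabla\Big(\bu_f\cdot g-\frac12|\bu_f|^2+\bar p\Big)=0 .
\end{equation}
Since $g$ is curl-free and $g-\bu_f=J/\balpha_f$, equation \eqref{eq_bernoulli} also reads
\[
\p_tg+\bu_f\cdot\nabla g+\nabla\bar p=-\frac1{\balpha_f}(\nabla\bu_f)^TJ .
\]
We multiply by $\balpha_f$ and use the mass equation of the liquid. This gives the third equation in \eqref{eq_macro}.

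With $h=P$, Proposition \ref{prop_flux} gives
\[
\p_t(nP)+\dv\big(nP\otimes\bu_g+n\langle\T(\psi^0)\rangle\big)=0 .
\]
We add \eqref{eq_bernoulli} and use \eqref{eq_T0}. By \eqref{eq_legendre}, we have $nP+g=k_g+k_f$, where $k_g=\balpha_g\brho_g\bu_g-J$ and $k_f=\balpha_fg=\balpha_f\bu_f+J$. The result is the balance of the total momentum,
\[
\p_t(k_g+k_f)+\dv\big(k_g\otimes\bu_g+k_f\otimes\bu_f+\bSigma\big)+\nabla\bar p=0 .
\]
Subtracting the third equation in \eqref{eq_macro}, we obtain the fourth one. This ends the proof of Theorem \ref{thm_cvgce}. \qed

\medskip

Two consequences concern the description of the dispersed phase. First, the interfacial area obeys the closed equation
\[
\p_ta+\dv(a\bu_g)=\frac{2a}{3\balpha_g}\big(\p_t\balpha_g+\dv(\balpha_g\bu_g)\big).
\]
Second, if $d_\eps\to0$, the distribution $\eps^3\sum_k\delta_{(c_k,\dot c_k,R_k/\eps)}$ of the bubbles converges to $n\,dx\otimes\delta_{\bu_g}\otimes\delta_r$. In contrast with the distribution obtained in \cite{HMS2}, it is not carried by the velocity of the liquid.

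\section{An instability of the bubble dynamics}\label{sec_instability}

Numerical simulations show that bubbles moving through an ideal liquid tend to form clusters \cite{SD,Sme}. We prove here a version of this instability which holds for every lattice and every volume fraction. Let $F,r,m$ be constants that satisfy \eqref{eq_adm} with $X=F\xi$, and take $L=F$. We assume that a single bubble at rest is stable, in the sense that
\begin{equation}\label{eq_blake}
\frac\p{\p r}\Big(\mathrm p_g(m/v)-\frac{2\bar\gamma_s}r\Big)<0 .
\end{equation}
Let $\zin$ be the corresponding profile with $\bu_g=0$ and a constant velocity $\bu_f$. It defines a stationary solution of \eqref{eq_macro}.

\begin{Thm}\label{thm_instability}
There exists $w_0>0$ such that, if $0<|\bu_f|<w_0$, the following holds for some $\lambda,c,C>0$. For every even $N$ and every $t>0$, there is a profile
\[
\zine=\zin+z_1+z_2\cos(\pi N\xi_1),\qquad|z_1|+|z_2|\leq Ce^{-\lambda t/\eps},
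\]
with constant $z_1,z_2$, whose microscopic solution exists on $[0,t]$ and satisfies $|\dot c_k(t)|+|\dot R_k(t)|\geq c$ for at least half of the bubbles.
\end{Thm}

For these data, $d_\eps\leq C\eps^{-1}e^{(\pi s_0-\lambda t)/\eps}$. So the time $T$ in Theorem \ref{thm_cvgce} cannot exceed $\pi s_0/\lambda$. If we choose instead $t=1/\ln N$, then $\zine$ tends to $\zin$ in $C^\infty$ and in every Gevrey class of index larger than $1$. The velocities $(\dot c_k,\dot R_k)$ nevertheless depart from zero by a fixed amount, in a time that tends to $0$.

The proof combines the polarization fields of Hashin and Shtrikman \cite{HS} with the argument of Earnshaw's theorem, in the spirit of Braunbek's work on polarizable bodies \cite{Bra}.

\begin{proof}
\emph{Reduction to two bubbles.} Let $(\bar Q_k,\bar P,r,m)$ be the lattice configuration of $\zin$. Its potential is the function $\chi$ associated with some $e\neq0$. Consider the configurations
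\[
Q_k=\bar Q_k+Q_*+(-1)^{k_1}q,\qquad(P_k,v_k)=(\bar P,v)+(-1)^{k_1}\mathsf p,\qquad Q_*,q,\mathsf p\in\R^4 .
\]
They have two bubbles per period, which we call $B_0$ and $B_1$. The Hamiltonian does not depend on $Q_*$, so the sum of the two momenta is conserved. By Proposition \ref{prop_ode}, this family is invariant, and
\[
q'=\tfrac12\p_{\mathsf p}H(q,\mathsf p),\qquad\mathsf p'=-\tfrac12\p_qH(q,\mathsf p).
\]
A shift of the labels gives $H(-q,-\mathsf p)=H(q,\mathsf p)$, and \eqref{eq_parity} gives $H(-q,\mathsf p)=H(q,\mathsf p)$. Hence the origin is an equilibrium, and the Hessian of $H$ there consists of two diagonal blocks $H_{qq}$ and $H_{\mathsf p\mathsf p}$.

When $e=0$, the function $H(0,\mathsf p)$ is the sum of a positive definite quadratic form in the impulse, with coefficients depending on the volumes, and of $W(v+\mathsf p_4)+W(v-\mathsf p_4)$. Condition \eqref{eq_blake} means that $W''(v)>0$. So $H_{\mathsf p\mathsf p}$ is positive definite for $e=0$, and by continuity for $|\bu_f|<w_0$.

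\smallskip
\emph{The block $H_{qq}$ has a negative eigenvalue.} We work on the torus of the doubled lattice. We extend $\chi$ to the balls as a smooth odd function such that $\chi-e\cdot y$ is $F\Z^3$-periodic. For $i=0,1$, let $\tau_i=\mathbf 1_{B_i}\nabla\chi$, and let $\phi_i$ be a periodic solution of $\Delta\phi_i=\dv\tau_i$. The field $\mathbf 1_\F\nabla\chi$ is divergence-free, so $\nabla\chi=e+\nabla\phi_0+\nabla\phi_1$.

We translate $B_1$ by a small vector $h$ and take the trial function
\[
\psi^h(y)=e\cdot y+\phi_0(y)+\phi_1(y-h).
\]
We keep $\mathsf p=0$, and we choose each $\varphi_i$ equal to the mean of $\psi^h$ on the corresponding sphere, so that the $b_i$ in \eqref{eq_I} vanish. This defines a smooth map $q(h)$ with $q(0)=0$. The value of $m U_0$ in \eqref{eq_I} is $\int_{B_0}(\nabla\phi_1(y-h)-\nabla\phi_1(y))\,dy$. It is $O(|h|^2)$, because $\nabla\phi_1$ is even with respect to the center of $B_0$. The same holds for $U_1$.

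Next, let $\sigma_i=\nabla\phi_i-\tau_i$, which is divergence-free, and let
\[
\mathcal J(h)=\frac12\int|e+\sigma_0(y)+\sigma_1(y-h)|^2\,dy,
\]
the integral being over the whole torus. The integrand equals $|\nabla\psi^h|^2$ in the liquid and $|\nabla\phi_1(y-h)-\nabla\phi_1(y)|^2$ in $B_0$. Since $H$ is a minimum over $\psi$, we deduce
\begin{equation}\label{eq_trial}
H(q(h),0)\leq2W(v)+\mathcal J(h)-\frac12\int_{B_0}|(\nabla^2\phi_1)h|^2+O(|h|^3),
\end{equation}
with equality at $h=0$. On the other hand, $\nabla\phi_0$ is orthogonal to divergence-free fields. So, up to a constant,
\[
\mathcal J(h)=\int\sigma_0(y)\cdot\sigma_1(y-h)\,dy=-\int_{B_0}\tau_0(y)\cdot\nabla\phi_1(y-h)\,dy .
\]
This is a harmonic function of $h$, because $\phi_1$ is harmonic outside $\overline{B_1}$. Therefore \eqref{eq_trial} implies
\[
\Delta_h\big[H(q(h),0)\big]_{h=0}\leq-\int_{B_0}|\nabla^2\phi_1|^2 .
\]
Suppose that the right-hand side vanishes. Then, by analyticity, $\phi_1$ is affine on the connected complement of the translates of $\overline{B_1}$, and being periodic it is constant there. The same is true of $\phi_0$ outside $\overline{B_0}$, since $\nabla\phi_0$ is a translate of $\nabla\phi_1$. Thus $\nabla\chi=e$ in the liquid, which contradicts $\p_\nu\chi=0$. So the Laplacian is negative. As $\p_qH(0,0)=0$, the block $H_{qq}$ has a negative eigenvalue.

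\smallskip
\emph{Conclusion.} The linearized equation is $q''=-\frac14H_{\mathsf p\mathsf p}H_{qq}\,q$. The matrix $H_{\mathsf p\mathsf p}H_{qq}$ is similar to $H_{\mathsf p\mathsf p}^{1/2}H_{qq}H_{\mathsf p\mathsf p}^{1/2}$, so it has a negative eigenvalue, and the linearization has a positive one. The unstable manifold theorem provides a nonzero solution, defined for $\tau\leq0$, such that $|(q,\mathsf p)(\tau)|\leq Ce^{\lambda\tau}$ with $\lambda>0$.

The velocities $(U_k,b_k)$ cannot vanish identically along this solution. Otherwise the centers and radii would be those of the lattice, the potential would be $\chi$ up to a constant, and $(q,\mathsf p)$ would be zero. After a translation in time, we may thus assume that $|U_k|+|b_k|=c>0$ at $\tau=0$ for one parity of $k_1$. We take as microscopic data the state at $\tau=-t/\eps$, with $Q_*=0$. Since $\cos(\pi N\xi_1)=(-1)^{k_1}$ at $\xi=\eps k$, these data are sampled from a profile of the announced form. Finally, $\dot c_k=U_k$ and $\dot R_k=b_k$, which concludes the proof.
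\end{proof}

\appendix

\section{Proof of Proposition \ref{prop_screening}}\label{app_screening}

\subsection*{Holomorphic extension}
Let $\F_M^*$ be the complement of the closed balls $\overline{B_k^*}$, $k\in I_M$. Let $V_M$ be the Hilbert space of complex functions that are $H^1$ on bounded parts of $\F^*_M$ and satisfy
\[
\|\zeta\|_{V_M}^2=\int_{\F_M^*}|\nabla\zeta|^2+\sum_{k\in I_M}\Big|\int_{S_k^*}\zeta\Big|^2<\infty .
\]
For real $Z$, the change of variables \eqref{eq_Lambda} turns the equation \eqref{eq_EL} for $\psi^M$ into
\begin{equation}\label{eq_pullback}
\mathfrak a(\psi^M\circ\Lambda,\zeta)=\mathfrak l(\zeta)\qquad\text{for all }\zeta\in V_M .
\end{equation}
Here, with $\mathbb B=(\det\nabla\Lambda)(\nabla\Lambda)^{-1}(\nabla\Lambda)^{-T}$ and $\lambda_k=(r_k/r_k^*)^2$,
\begin{align*}
\mathfrak a(\sigma,\zeta)&=\int_{\F_M^*}\mathbb B\nabla\sigma\cdot\nabla\zeta+\sum_{k\in I_M}\frac{\lambda_k^2}{m_k}\Big(\int_{S_k^*}\sigma\nu\cdot\int_{S_k^*}\zeta\nu+\frac53\int_{S_k^*}\sigma\int_{S_k^*}\zeta\Big),\\
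\mathfrak l(\zeta)&=\sum_{k\in I_M}\frac{\lambda_k}{m_k}\int_{S_k^*}\Big(\frac{20\pi}3r_k^2\varphi_k-P_k\cdot\nu\Big)\zeta .
\end{align*}
The moment $\int_{S_k^*}\zeta\nu$ is controlled by the $L^2$ norm of $\nabla\zeta$ in the shell of width $\delta/2$ around $B_k^*$, and these shells are disjoint. So $\mathfrak a$ is bounded on $V_M$, uniformly in $M$. Since $|\varphi_k|\leq CM$ on $I_M$, the norm of $\mathfrak l$ is at most $CM^{5/2}$.

Both forms depend holomorphically on $Z$ in the complex ball $|Z-Z^*|_M<\eta$. For $\eta$ small, we have $|\mathbb B-I|\leq1/2$ and $\mathrm{Re}(\lambda_k^2/m_k)\geq c>0$ on this ball. Therefore $\mathrm{Re}\,\mathfrak a(\zeta,\overline\zeta)\geq c\|\zeta\|_{V_M}^2$. By the Lax--Milgram theorem, \eqref{eq_pullback} has a unique solution $\Psi^M[Z]\in V_M$. It is holomorphic in $Z$, it equals $\psi^M\circ\Lambda$ for real $Z$, and
\begin{equation}\label{eq_poly}
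\|\Psi^M[Z]\|_{V_M}\leq CM^{5/2}.
\end{equation}

\subsection*{Exponential decay}
We introduce the local energies
\[
e_k(\sigma)=\int_{\F^*}\theta_k^*|\nabla\sigma|^2+\Big|\int_{S_k^*}\sigma\Big|^2,\qquad\mathcal E_i(\sigma)=\sum_{k\in I_i}e_k(\sigma).
\]
A function $\sigma$ can be extended to each bubble with a gradient controlled in $L^2$ by its gradient in the surrounding shell. We apply the Poincar\'e inequality to this extension in $B(C_k^*,4/\delta)$, with $\int_{S_k^*}\sigma$ as normalization. Since $|C_k^*-C_j^*|\geq\delta|k-j|$, this gives an integer $\ell=\ell(\delta)$ such that
\begin{equation}\label{eq_poincare}
\|\sigma\|^2_{H^1(\F^*\cap B(C_k^*,4/\delta))}\leq C\sum_{j\in k+I_\ell}e_j(\sigma).
\end{equation}
Enlarging $\ell$, we may also assume that the supports of $\theta_k^*$ and $\theta_j^*$ are disjoint unless $j\in k+I_\ell$. Inequality \eqref{eq_poincare} controls $\sigma$ itself, and not only its gradient. This is the origin of the screening.

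Let $M>M_0$, where $M_0$ is large compared with $\ell$, and set $\sigma=\Psi^M-\Psi^{M-1}$ on $\F_M^*$. Let $\Theta_i=\sum_{k\in I_i}\theta_k^*$ for $3\ell\leq i\leq M-4\ell$. On the support of $\Theta_i$, the problems \eqref{eq_pullback} of orders $M$ and $M-1$ have the same domain, coefficients and data. Hence $\mathfrak a(\sigma,\Theta_i\overline\sigma)=0$.

The function $\Theta_i$ equals $1$ on $S_k^*$ if $k\in I_i$, and $0$ on the other spheres. Its gradient is supported in the union of the supports of the $\theta_k^*$ with $k\in I_i\setminus I_{i-\ell}$. Taking the real part and using \eqref{eq_poincare}, we obtain
\[
\mathcal E_i(\sigma)\leq C\int_{\F^*}|\nabla\Theta_i|\,|\sigma|\,|\nabla\sigma|\leq C\big(\mathcal E_{i+2\ell}(\sigma)-\mathcal E_{i-2\ell}(\sigma)\big).
\]
As $\mathcal E_{i-2\ell}\leq\mathcal E_i$, it follows that $\mathcal E_{i-2\ell}\leq\frac C{C+1}\mathcal E_{i+2\ell}$. We iterate this inequality about $M/(4\ell)$ times. Together with \eqref{eq_poincare} and \eqref{eq_poly}, this yields
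\[
\|\sigma\|_{H^1(D)}^2\leq C\mathcal E_\ell(\sigma)\leq CM^5e^{-cM}\leq Ce^{-2\kappa M}
\]
for some $\kappa>0$. The bound on $\hat\psi^{M_0}$ follows from \eqref{eq_poincare} and \eqref{eq_poly}, and the bound on $\hat\psi^M$ by summation. Item i) is proved.

Assume finally that $Z^*$ is periodic. By \eqref{eq_EL}, the function $\sigma=\psi[Z^*]-\psi^M[Z^*]$ also satisfies $\mathfrak a(\sigma,\Theta_i\overline\sigma)=0$. Since $\nabla\psi[Z^*]$ is periodic, we have $\mathcal E_M(\sigma)\leq C'M^5$, where $C'$ may depend on $Z^*$. The same iteration shows that $\psi^M[Z^*]$ tends to $\psi[Z^*]$ in $H^1(D)$ as $M\to\infty$. Summing the estimate of item i) over the indices larger than $M$, we obtain item ii), with a constant that depends only on $\delta$. \qed

\end{document}
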